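\documentclass[10pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}

\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Ex}{\mathrm{Ex}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem*{conj*}{Chowla's conjecture, for a global function field}
\newtheorem*{thmA*}{Theorem A}
\newtheorem*{thmB*}{Theorem B}
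\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}


\begin{document}
\title{Chowla's conjecture for global function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C$ be a curve of any genus, over any finite field. We prove Chowla's conjecture for the function field of $C$: the correlations of the M\"obius function, of every order, averaged over the sections of a line bundle, tend to zero as the degree grows. The convergence is uniform in the line bundle and in the shifts, and all factors but one may be replaced by arbitrary multiplicative functions bounded by $1$ (Theorem A). Consequences include the analogue of the Corr\'adi--K\'atai conjecture, and Chowla's conjecture for products of translates of a norm form.

The main step compares the translates of the M\"obius function to independent random signs (Theorem B). It uses many line subbundles of a Frobenius pushforward at once.
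\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}

Let $\mu$ be the M\"obius function, and let $h_1,\dots,h_k$ be distinct natural numbers. The conjecture named after Chowla \cite{Ch} predicts that
\[\sum_{n\leq X}\mu(n+h_1)\cdots\mu(n+h_k)=o(X).\]
For $k=1$, this is the prime number theorem. With logarithmic weights, it was proved by Tao for $k=2$ \cite{Ta}, and by Tao and Ter\"av\"ainen for odd $k$ \cite{TT}. A proof of the unweighted case $k=2$ was recently announced in \cite{Op}.

The question makes sense for every global field. Let $C$ be a smooth projective geometrically connected curve over $\F_q$, of characteristic $p$, with function field $K$. For an effective divisor $Z$, put $\mu(Z)=(-1)^r$ if $Z$ is a sum of $r$ distinct closed points, and $\mu(Z)=0$ otherwise. The intervals of $\mathbb Z$ are replaced by the Riemann--Roch spaces $L(D)=H^0(C,\cO(D))$. A nonzero $f\in L(D)$ has a divisor of zeros
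\[Z_D(f):=\dv(f)+D.\]

\begin{conj*}\quad\\
Fix $C$ and $k\geq1$. For distinct $h_1,\dots,h_k\in L(D)$, one has
\[\sum_{f\in L(D)}\mu(Z_D(f+h_1))\cdots\mu(Z_D(f+h_k))=o(q^{\deg D}),\qquad \deg D\to\infty.\]
\end{conj*}

The literature on this problem is devoted to $C=\mathbb P^1$, that is, to $\F_q[T]$. In the other regime, where the degree is fixed and $q\to\infty$, cancellation was obtained by Carmon and Rudnick \cite{CR} and by Carmon \cite{Ca}. For fixed $q$, the decisive advance is due to Sawin and Shusterman \cite{SS}. They proved the conjecture for $\F_q[T]$, with a power saving and with uniformity in the shifts, when $p$ is odd and $q>e^2p^2k^2$. For arbitrary $q$, Klurman, Mangerel and Ter\"av\"ainen \cite{KMT} treated $k=2$, on average over the degree.

In this article, we prove the conjecture for every curve, every $q$ and every $k$.

\begin{thmA*}(Special case. The general statement is in \S\ref{SecStat}.)\\
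The conjecture above holds, uniformly in $D$ and in $h_1,\dots,h_k$.
\end{thmA*}

\subsection{The obstacle.}
Call \emph{leaf} a family of sections of the shape $F+ts^p$, where $F$ and $t$ are given and $s$ varies. Along a leaf, $d(f/t)$ is constant, and $\mu$ is a product of local characters, attached to the zeros of this differential. This phenomenon goes back to Conrad, Conrad and Gross \cite{CCG} (see \cite{CC} for higher genus), and it is the starting point of \cite{SS}.

If $\deg D=n$, one is thus led to character sums of length $q^{n/p}$, with conductor of degree about $kn$. In \cite{SS} they are bounded by $\ell$-adic cohomology. The Betti numbers are exponential in $n$, which is why $q$ has to be large.

\subsection{How to get around it.}
We do not estimate these sums in general. We only treat \emph{friable} leaves, for which every zero of the differential has degree a little smaller than $n/p$. There, the $q$-analogue of van der Corput's method (Heath-Brown \cite{HB}, Graham and Ringrose \cite{GR}) applies over any finite field.

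Friable leaves make up a small positive proportion of all leaves. But $K$ has dimension $p$ over $K^p$, so that there are infinitely many directions $t$ to choose from. Distinct directions are almost orthogonal. Hence, taking many of them, their friable leaves cover $L(D)$ evenly, after a bounded reweighting. This yields the following.

\begin{thmB*}(Informal version. See \S\ref{SecStat}.)\\
There is a constant $\kappa$, depending only on $p$, such that any fixed number of translates of $\mu$ is asymptotically dominated, in the convex order, by $\kappa$ times a vector of independent random signs.
\end{thmB*}

To pass from Theorem B to Theorem A, we use multiplicativity. As in \cite{Ta}, we dilate the pattern $(f+h_1,\dots,f+h_k)$. Here the dilating factors are linearly equivalent divisors with many points, so that all dilates live in a single Riemann--Roch space. This is why no average over the degree is needed. Each section met in this way typically belongs to many dilated patterns. A random sampling argument, borrowed from the work of Katz and Trevisan on locally decodable codes \cite{KT}, then shows that the last $k-1$ factors carry too little information to correlate with the first one.

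The logical dependencies are as follows.
\[\xymatrix@R=1.5em@C=2.2em{
*+[F]{\txt{Local factors (\S\ref{SecFact})}}\ar@{=>}[r] & *+[F]{\txt{Friable leaves (\S\ref{SecLeaf})}}\ar@{=>}[d] & \\
*+[F]{\txt{Friable differentials (\S\ref{SecFri})}}\ar@{=>}[r] & *+[F]{\txt{Theorem B (\S\ref{SecB})}}\ar@{=>}[r] & *+[F]{\txt{Theorem A (\S\ref{SecA})}}}\]
Applications are collected in the Appendix.

\section{Recollections on curves over finite fields.}

\subsection{Conventions.}
The curve $C$, of genus $g$, is fixed throughout. The letter $P$ denotes a closed point, with residue field $\F_P$. For a divisor $Y$, put $|Y|=q^{\deg Y}$. The symbol $\E$ denotes an expectation, by default for the uniform measure on a finite set.

Implied constants may depend on $C$, and on the data declared to be fixed. The notation $o(1)$ refers to the degree of the main divisor tending to infinity. It is uniform in all data which are not fixed.

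The zero section is considered to vanish on every divisor, and every arithmetic function takes the value $0$ at $Z_D(0)$.

\subsection{Counting.}
We use the following classical facts (see \cite{Ro}).
\begin{itemize}
\item There are divisors of every degree. For every effective divisor $B$, the group of degree zero ray classes modulo $B$ is finite.
\item There are $q^d/d+O(q^{d/2})$ closed points of degree $d$, and $O(q^d)$ effective divisors of degree $\leq d$.
\item An effective divisor of degree $d$ has at most $q^{o(d)}$ effective subdivisors.
\end{itemize}

\begin{lem}\label{LemRR}
Fix an effective divisor $B$. Let $D$ have large degree $n$, and let $f$ be uniformly distributed in a coset of $L(D-B)$ in $L(D)$. Let $Y$ be an effective divisor, and let $f_{|Y}$ be the image of $f$ in $H^0(\cO(D)_{|Y})$.
\begin{itemize}
\item[i)] If $Y$ is disjoint from $B$ and $\deg Y\leq n-\deg B-2g$, then $f_{|Y}$ is uniformly distributed.
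\item[ii)] If $\deg Y\leq n+2g$, then $f_{|Y}$ takes each value with probability $O(|Y|^{-1})$.
\end{itemize}
\end{lem}

\begin{proof}
For i), note that $H^1(\cO(D-B-Y))=0$. For ii), a fibre of $f\mapsto f_{|Y}$ has at most $\#L(D-Y)\leq q^{\max(0,\,n-\deg Y+1)}$ elements.
\end{proof}

We also need Weil's bounds \cite{We}. Let $\F$ be a finite field, and let $c_1,\dots,c_N\in\F$ be distinct, with $N\geq1$. If $p$ is odd and $\chi$ is the quadratic character, then
\begin{equation}\label{WeilOdd}
\Big|\sum_{x\in\F}\chi\Big(\prod_i(x+c_i)\Big)\Big|\leq N\sqrt{\#\F}.
\end{equation}
If $p=2$ and $b_1,\dots,b_N\in\F$ are not all zero, then
\begin{equation}\label{WeilEven}
\Big|\sum_{x\neq c_1,\dots,c_N}(-1)^{\Tr\sum_i b_i/(x+c_i)}\Big|\leq 3N\sqrt{\#\F}.
\end{equation}
Here and below, $\Tr$ is the trace to $\F_2$.

\subsection{Frobenius and exact differentials.}
Let $\Fr$ be the absolute Frobenius of $C$. Then $\Fr_*\cO(D)$ is a vector bundle of rank $p$, and
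\[\Fr_*\cO(D)\otimes\cO(E)=\Fr_*\cO(D+pE).\]
Let $\cB=\Fr_*\cO/\cO\subset\Fr_*\Omega^1$ be the bundle of locally exact differentials \cite{Ra}. It has rank $p-1$ and Euler characteristic $0$. For a divisor $E$ of degree $m$, put
\[\Ex(E):=H^0(\cB(E))=\{\omega\in dK:\ \omega=0\text{ or }\dv(\omega)+pE\geq0\}.\]
If $m>2g-2$, then $H^1(\cO(E))=0$, so that $\Ex(E)=dL(pE)$ has $q^{(p-1)m}$ elements. For $0\neq\omega\in\Ex(E)$, put
\[R(\omega):=\dv(\omega)+pE.\]
This is an effective divisor of degree $pm+2g-2$. If $p=2$, its multiplicities are even.

\begin{defi}
Let $F\in L(pE)$, with $dF\neq0$. The points of $R(dF)$ are the critical points of $F$. A critical point is simple if its multiplicity is $1$ (for $p$ odd), or $2$ (for $p=2$).
\end{defi}

\begin{rem}\label{RemLocal}
Let $u$ be a uniformizer at $P$, and expand $u^{p\ord_PE}F=\sum_{i\geq0}a_iu^i$ in $\F_P[[u]]$. Then $P$ is a simple critical point if and only if $a_1=0$, and $a_2\neq0$ (for $p$ odd) or $a_3\neq0$ (for $p=2$). If $P$ has multiplicity $e\geq1$ in $R(dF)$, then $a_i=0$ for all $i<e$ prime to $p$. There are at least $\lfloor e/2\rfloor$ such indices.
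\end{rem}

\section{Statement of Theorems A and B.}\label{SecStat}

A function $\beta$ on effective divisors is \emph{multiplicative} if $\beta(0)=1$, and $\beta(Y+Z)=\beta(Y)\beta(Z)$ whenever $Y$ and $Z$ are disjoint.

\begin{defi}
A function of M\"obius type is a multiplicative function $\nu$, with values in $\{0,\pm1\}$, such that
\[\sum_{P:\ \nu(P)\neq-1}|P|^{-1}<\infty.\]
\end{defi}

The main examples are $\mu$, and the Liouville function $\lambda(\sum n_PP)=(-1)^{\sum n_P}$.

\begin{thmA*}
Fix a function $\nu$ of M\"obius type, an integer $k\geq1$, effective divisors $B_1,\dots,B_k$, and $\eps>0$. There exists $n_0$ with the following property.

Let $D$ be a divisor of degree $\geq n_0$. Let $h_i\in L(D+B_i)$, for $i=1,\dots,k$, be such that $h_i\neq h_1$ for $i\geq2$. Let $\beta_2,\dots,\beta_k$ be complex multiplicative functions, with $|\beta_i|\leq1$. Then, writing $Z_i(f):=Z_{D+B_i}(f+h_i)$, one has
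\[\Big|\E_{f\in L(D)}\ \nu(Z_1(f))\prod_{i=2}^k\beta_i(Z_i(f))\Big|\leq\eps.\]
\end{thmA*}

The statement of the Introduction is the case $B_i=0$ and $\nu=\beta_i=\mu$. The divisors $B_i$ account for congruence conditions, and for linear forms (see the Appendix).

\begin{rem}
Our proof gives no useful rate of convergence. In the range covered by \cite{SS}, the bound obtained there is much stronger.
\end{rem}

For Theorem B, it is convenient to allow arbitrary modifications of $\mu$ at finitely many points.

\begin{defi}
A function $\nu$ on effective divisors is admissible if
\[\nu(Z)=\prod_P\nu_P(\ord_PZ),\]
where each $\nu_P:\mathbb Z_{\geq0}\to\{0,\pm1\}$ has finite support, and is the sequence $(1,-1,0,0,\dots)$ for all $P$ outside a finite set. The points of that set are called exceptional.
\end{defi}

\begin{thmB*}
There is a constant $\kappa$, depending only on $p$, with the following property. Fix an admissible function $\nu$, an effective divisor $B$, and an integer $l\geq1$.

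Let $D$ be a divisor, and let $h_1,\dots,h_l\in L(D)$ be distinct. Let $\Phi:\R^l\to\R$ be convex, and $1$-Lipschitz for the sup norm. Then, as $\deg D\to\infty$,
\[\E_{z\in L(D-B)}\ \Phi\Big(\big(\nu(Z_D(z+h_i))\big)_{1\leq i\leq l}\Big)\ \leq\ \E\,\Phi(\kappa\mathbf r)+o(1),\]
where $\mathbf r$ is uniformly distributed in $\{\pm1\}^l$.
\end{thmB*}

\begin{rem}
What matters for Theorem A is that $\kappa$ depends neither on $B$, nor on $l$.
\end{rem}

\section{Factorizing the M\"obius function.}\label{SecFact}

For polynomials, $\mu$ is computed by Pellet's discriminant formula, or by Berlekamp's analogue \cite{Be} if $p=2$. In this section, both are replaced by Artin reciprocity, which is insensitive to the genus and to the characteristic.

\subsection{Local signs.}
Let $M/N$ be a finite separable extension of local fields. The Galois group of $N$ permutes the embeddings of $M$ in a separable closure. By class field theory, the signature of this action is a character
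\[\delta_{M/N}:N^\times\to\{\pm1\}.\]
For an intermediate field $N'$, the formula for the determinant of an induced representation \cite[Proposition 1.2]{De} reads
\begin{equation}\label{Tower}
\delta_{M/N}=(\delta_{M/N'})_{|N^\times}\cdot\delta_{N'/N}^{[M:N']}.
\end{equation}

\begin{defi}
Let $f\in K$, with $df\neq0$, and let $P$ be a closed point which is not a zero of $f$. Let $N$ be the closure of $\F_q(f)$ in the completion $K_P$. We put
\[\sgn_P(f):=\delta_{K_P/N}(f).\]
\end{defi}

If $f$ is regular at $P$ and $df$ does not vanish there, then $K_P/N$ is unramified and $f$ is a unit, so that $\sgn_P(f)=1$.

\begin{lem}\label{LemRec}
Assume that $df\neq0$, and that the zeros of the function $f$ are simple. If they form $r$ closed points, of total degree $d$, then
\[(-1)^{d-r}=\prod_{P:\ f(P)\neq0}\sgn_P(f),\]
poles being included in the product.
\end{lem}

\begin{proof}
Apply the reciprocity law to the signature character of the separable extension $K/\F_q(f)$, and to the principal id\`ele $f$. At the place $f=0$, the character is unramified and $f$ is a uniformizer. The contribution of that place is the signature of Frobenius on the geometric zeros of $f$, namely $(-1)^{d-r}$. Any other place contributes the product of the $\sgn_P(f)$, for $P$ above it.
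\end{proof}

\begin{lem}\label{LemSign}
Write $K_P=\F_P((u))$, and assume that $f=a_0+a_1u+\cdots$, with $a_0\neq0$. Let $e=\ord_P(df)<\infty$.
\begin{itemize}
\item[i)] If $p$ is odd, then $\sgn_P(f)=\chi_P(a_0)^e$, for the quadratic character $\chi_P$ of $\F_P$.
\item[ii)] If $p=2$ and $e=2$, then $\sgn_P(f)=(-1)^{\Tr(a_2^3/(a_3^2a_0))}$.
\end{itemize}
\end{lem}

\begin{proof}
Put $w=f-a_0$ and $N'=\F_P((w))$. Since $N'/N$ is unramified and $f$ is a unit, (\ref{Tower}) gives $\sgn_P(f)=\delta_{K_P/N'}(a_0+w)$.

The extension $K_P/N'$ is totally ramified, with different generated by $dw/du$. Its discriminant $\Delta$ thus has valuation $e$. For odd $p$, the character $\delta_{K_P/N'}$ is the tame Hilbert symbol $(\Delta,\cdot)$. This proves i).

In case ii), we have $w=a_2u^2+a_3u^3+\cdots$, with $a_3\neq0$. If $a_2=0$, the extension is tame of degree $3$. Inertia then acts by even permutations, and the sign is $1$, as claimed. If $a_2\neq0$, Weierstrass preparation gives
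\[w+a_2X^2+a_3X^3+\cdots=(X^2+c_1X+c_0)(b_0+b_1X+\cdots)\]
in $\F_P[[w]][[X]]$, with $b_0\equiv a_2$ and $b_1\equiv a_3$ modulo $w$. Comparing coefficients, $c_0=w/b_0$ and $c_1=wb_1/b_0^2$. Thus $u/c_1$ is a root of
\[X^2+X=c_0/c_1^2\in \frac{a_2^3}{a_3^2\,w}+\F_P[[w]].\]
By Schmid's formula \cite[XIV, \S5]{Se}, the character attached to $X^2+X=x$ is $y\mapsto(-1)^{\Tr\operatorname{Res}(x\,dy/y)}$. Take $y=a_0+w$.
\end{proof}

\begin{lem}\label{LemHensel}
Let $f,\tilde f\in K$ have the same nonzero value $a_0\in\F_P\cup\{\infty\}$ at $P$, with $df\neq0$. Put $w=f-a_0$ if $a_0$ is finite, and $w=1/f$ otherwise. Define $\tilde w$ likewise. If
\[\ord_P(\tilde w-w)\geq2\ord_P(dw)+2,\]
then $\sgn_P(\tilde f)=\sgn_P(f)$.
\end{lem}

\begin{proof}
Write $w(u+y)=w+w'y+y^2G(u,y)$, with $G\in\F_P[[u,y]]$. For $y=w'z$, the equation $w(u+y)=\tilde w$ becomes
\[z+z^2G(u,w'z)=(\tilde w-w)/w'^2.\]
The right side lies in $u^2\F_P[[u]]$, so Hensel's Lemma gives a solution $z$ in that ideal. Then $u\mapsto u+y$ is an automorphism of $K_P$, sending $f$ to $\tilde f$.
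\end{proof}

\subsection{Restriction to a leaf.}

\begin{prop}\label{PropFact}
Let $\nu$ be admissible. Let $E$ be an effective divisor, whose support contains the exceptional points, and such that $\nu_P(j)=0$ for $P\in\supp E$ and $j\geq p\ord_PE$. Let $F\in L(pE)$, with $dF\neq0$, and put $e_P=\ord_PR(dF)$. Then, for $s\in L(E)$,
\[\nu(Z_{pE}(F+s^p))=(-1)^{p\deg E}\prod_P\varphi_P(s),\]
where $P$ runs through $\supp E\cup\supp R(dF)$, and where the functions $\varphi_P:L(E)\to\{0,\pm1\}$ have the following properties.
\begin{itemize}
\item[i)] If $p$ is odd and $P\notin\supp E$, then $\varphi_P(s)=\chi_P(F(P)+s(P)^p)^{e_P}$.
\item[ii)] If $p=2$, $P\notin\supp E$ and $e_P=2$, expand $F=\sum a_iu^i$ and $s=\sum s_iu^i$. Put $x=a_0+s_0^2$ and $y=a_2+s_1^2$. Then $\varphi_P(s)=0$ if $x=0$, and otherwise
\[\varphi_P(s)=(-1)^{\Tr(y^3/(a_3^2x))}.\]
\item[iii)] In all cases, $\varphi_P$ is invariant under translation by $L(E-n_PP)$, where
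\[n_P=2e_P+2+p\ord_PE.\]
\end{itemize}
\end{prop}

\begin{proof}
Put $f=F+s^p$ and $j_P=\ord_PZ_{pE}(f)$. Note that $df=dF$.

For a critical point $P\notin\supp E$, set $\varphi_P(s)=0$ if $f(P)=0$, and $\varphi_P(s)=\sgn_P(f)$ otherwise. For $P\in\supp E$, set $\varphi_P(s)=0$ if $\nu_P(j_P)=0$. Otherwise $f$ has a pole at $P$, and we set
\[\varphi_P(s)=\nu_P(j_P)(-1)^{j_P\deg P}\sgn_P(f).\]
If some $\varphi_P(s)$ vanishes, then so does $\nu(Z_{pE}(f))$, because a critical zero is a multiple zero. If none does, the zeros of the function $f$ are simple and lie outside $\supp E$. Their total degree is that of the poles, $p\deg E-\sum_{P\in\supp E}j_P\deg P$. The product formula then follows from Lemma \ref{LemRec}. Items i) and ii) follow from Lemma \ref{LemSign}.

For iii), add an element of $L(E-n_PP)$ to $s$. This replaces $f$ by $\tilde f$, with $\ord_P(\tilde f-f)\geq2e_P+2$. If $P\notin\supp E$, either $f$ and $\tilde f$ both vanish at $P$, or Lemma \ref{LemHensel} applies directly. Let $P\in\supp E$. If $f$ has no pole at $P$, neither has $\tilde f$, and both values of $\varphi_P$ are zero. If $f$ has a pole of order $d\leq p\ord_PE$, so does $\tilde f$, and
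\[\ord_P(1/\tilde f-1/f)\geq2e_P+2+2d,\qquad\ord_Pd(1/f)=e_P-p\ord_PE+2d\leq e_P+d.\]
Again, Lemma \ref{LemHensel} applies.
\end{proof}

\section{Friable differentials.}\label{SecFri}

\begin{prop}\label{PropFri}
There are constants $0<\eta<1/2$ and $\kappa\geq1$, depending only on $p$, with the following property. Fix an effective divisor $B$. Let $E$ have large enough degree $m$. Then, in every coset of $\Ex(E-B)$ in $\Ex(E)$, a proportion at least $1/\kappa$ of the elements $\omega$ are nonzero, and such that all points of $R(\omega)$ have degree $\leq(1-\eta)m$.
\end{prop}

Such differentials will be called \emph{friable}.

The divisor $R(\omega)$ has degree about $pm$, and it is equidistributed up to level $(p-1)m$. This leaves a cofactor of degree $m$, and the point is to gain slightly on that bound. A gain of the same nature, for values of binary forms, is obtained in \cite{BBDT}.

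\begin{proof}
Let $\omega$ be uniformly distributed in the coset. Let $0<\eps<10^{-3}$, to be chosen in terms of $p$. Let $\mathcal Y$ be the set of reduced effective divisors $Y$, all of whose points have degree in $(3\eps m,m/2]$, and such that
\[(p-1-2\eps)m<\deg Y\leq(p-1-\eps)m.\]

\emph{Step 1. There is $c>0$, depending only on $p$, such that $\sum_{Y\in\mathcal Y}|Y|^{-1}\geq c$ for large $m$.}

We only count divisors $Y=Y_0+Y_1+P$ of the following shape.

The divisor $Y_0$ is reduced, has its points of degree in $(3\eps m,m/100]$, and satisfies $\deg Y_0\leq m/50$. Without the last condition, the sum of the $|Y_0|^{-1}$ is $\prod(1+|P|^{-1})$, which tends to $1/(300\eps)$. For these weights, the mean of $\deg Y_0$ is $\sum\deg P/(1+|P|)\leq m/100$. By Markov's inequality, the last condition removes at most half of the sum.

The divisor $Y_1$ is a sum of $a:=5p-7$ distinct points, of degrees in $(\frac m5,(1+\frac1{50p})\frac m5]$. The sum of the $|Y_1|^{-1}$ tends to $c':=\log^a(1+\frac1{50p})/a!$. Note that
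\[0<\deg(Y_0+Y_1)-\big((p-1)m-2m/5\big)\leq m/25.\]

Finally, the condition on $\deg Y$ says that $\deg P$ lies in an interval of length $\eps m$, contained in $(m/4,2m/5)$. The sum of the $|P|^{-1}$ is then at least $2\eps$.

The three parts are determined by $Y$, so $c=c'/400$ is suitable.

\emph{Step 2. Equidistribution.}

Let $Y$ be a reduced effective divisor, disjoint from $B$. The restriction map $\cB\to\Fr_*(\Omega^1_{|Y})$ is onto, since $x^pdu$ is exact for all $x$. Its kernel $\cB_Y$ is a vector bundle of rank $p-1$ and Euler characteristic $-\deg Y$. Say that $Y$ is \emph{regular} if $H^1(\cB_Y(E-B))=0$. In that case, $\omega$ vanishes on $Y$ with probability exactly $|Y|^{-1}$.

Put $b=\deg B+g$, and choose a divisor $E_r$ of each degree $r\in\mathbb Z$. We claim that $Y$ is regular as soon as, for some $r$,
\begin{equation}\label{Crit}
H^0(\cB_Y(E_r))=0\quad\text{and}\quad\deg Y\leq m+(p-2)r-b.
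\end{equation}
Indeed, assume that $Y$ is not regular. By Serre duality, $\Omega^1\otimes\cB_Y(E-B)^\vee$ has a nonzero section. Multiplying it by the elements of $L(E-B-E_r)$, and using duality again, we get
\[m-r-b+1\leq\dim L(E-B-E_r)\leq h^1(\cB_Y(E_r))=\deg Y-(p-1)r.\]
This contradicts (\ref{Crit}).

The vanishing in (\ref{Crit}) holds when $pr+2g-2<\deg Y$. Take $r=\lfloor(\deg Y-2g)/p\rfloor$. For large $m$, we find that $Y$ is regular
\begin{equation}\label{Small}
\text{if }\deg Y\leq5m/4\ \text{ ($p$ odd)},\qquad\text{or if }\deg Y\leq m-b\ \text{ ($p=2$).}
\end{equation}
For $p=2$, all $Y\in\mathcal Y$ are thus regular. For odd $p$, consider the $Y\in\mathcal Y$ of a given degree $(p-1)m-x$, where $\eps m\leq x<2\eps m$. Take $r=m-\lfloor(x-b)/(p-2)\rfloor$. The inequality in (\ref{Crit}) holds. If $Y$ is not regular, some nonzero element of $\Ex(E_r)$ therefore vanishes on $Y$. The number of such $Y$ is at most
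\[q^{(p-1)r+o(m)}=|Y|\,q^{-x/(p-2)+o(m)}.\]
Hence irregular divisors contribute $o(1)$ to the sum of Step 1.

Let $N(\omega)$ be the number of $Y\in\mathcal Y$ on which $\omega$ vanishes. We have shown that
\[\E\,N(\omega)\geq c-o(1).\]

\emph{Step 3. Conclusion.}

Put $\eta=\eps/2$. The contribution of $\omega=0$ to $\E\,N(\omega)$ is $O(q^{-\eps m})$.

Assume that $\omega$ is nonzero and not friable, and that it vanishes on $Y\in\mathcal Y$. Let $P$ be a point of $R(\omega)$, of degree $>(1-\eta)m$. It does not lie on $Y$, and
\[0\leq\deg(R(\omega)-Y-P)<\tfrac52\eps m+2g<3\eps m.\]
Thus $Y$ is the part of $R(\omega)-P$ supported on points of degree $>3\eps m$. It follows that $N(\omega)=1$. Moreover, $\deg P\leq\deg R(\omega)-\deg Y\leq(1+3\eps)m$.

By (\ref{Small}), the probability that $\omega\neq0$ has a zero with degree in $((1-\eta)m,(1+3\eps)m]$ is at most
\[\log\frac{1+3\eps}{1-\eta}+o(1)\leq4\eps+o(1).\]
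For $p=2$, the points of degree $>m-b$ need a separate word. As $2P\leq R(\omega)$, their degree is at most $m+g$, so there are $O(q^m/m)$ of them. For each one, $\omega$ lies in $H^0(\Omega^1(2E-2P))$, which has $O(1)$ elements. They contribute $o(1)$.

Lastly, for $\omega\neq0$, the divisor $R(\omega)$ has at most $p/\eps$ points of degree $>3\eps m$, so $N(\omega)\leq2^{p/\eps}$. The probability that $\omega$ is friable is therefore at least $2^{-p/\eps}(c-4\eps-o(1))$. Take $\eps=c/8$.
\end{proof}

\section{Cancellation along friable leaves.}\label{SecLeaf}

\subsection{Differencing.}
For elements $u_1,\dots,u_r$ of an abelian group and $I\subset\{1,\dots,r\}$, put $u_I=\sum_{i\in I}u_i$.

\begin{defi}
Let $H$ be a subgroup of a finite abelian group $W$. A function $\varphi:W\to\{0,\pm1\}$ is $H$-mild if $|\varphi|$ is $H$-invariant, and
\[\prod_{I\subset\{1,2,3\}}\varphi(s+u_I)=|\varphi(s)|\qquad(s\in W,\ u\in H^3).\]
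\end{defi}

An $H$-invariant function is $H$-mild. Mildness is preserved by products, and by shrinking $H$.

\begin{lem}\label{LemVdC}
For $j=1,\dots,b$, let $\varphi_j$ be $H_j$-mild. Let $\psi:W\to[-1,1]$. Then
\[\big|\E\,\psi\varphi_1\cdots\varphi_b\big|^{8^b}\leq\E_{s\in W,\ u\in H_1^3\times\cdots\times H_b^3}\prod_{I\subset\{1,\dots,3b\}}\psi(s+u_I).\]
\end{lem}

\begin{proof}
Let $G_1,\dots,G_r$ be subgroups of $W$, let $w_i:W\to[-1,1]$ be $G_i$-invariant, and let $\Psi:W\to\R$. Then
\[\big|\E\,\Psi w_1\cdots w_r\big|^{2^r}\leq\E_{s\in W,\ u\in G_1\times\cdots\times G_r}\prod_I\Psi(s+u_I).\]
For $r=1$, this is the Cauchy--Schwarz inequality. In general, apply the case $r=1$ to $\Psi w_1\cdots w_{r-1}$ and $w_r$. Then use Jensen's inequality, and the induction hypothesis for the functions $\Psi(s)\Psi(s+u_r)$ and $w_i(s)w_i(s+u_r)$.

Now write $\varphi_j=|\varphi_j|\tilde\varphi_j$, with $\tilde\varphi_j=\varphi_j+1-|\varphi_j|$. Apply the inequality to $\Psi=\psi\prod\tilde\varphi_j$, listing each $H_j$ three times, with the functions $|\varphi_j|,1,1$. By mildness, $\prod_I\tilde\varphi_j(s+u_I)=1$ for every $j$.
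\end{proof}

\subsection{The estimate.}
Let $E$ be a divisor of degree $m$, and let $F_1,\dots,F_l\in L(pE)$ have nonzero differentials. Consider the following conditions.
\begin{itemize}
\item[(a)] Every $dF_i$ is friable.
\item[(b)] If a point $P$ has multiplicity $e\geq4$ in some $R(dF_i)$, then $e\deg P\leq m/10$.
\item[(c)] There is a point $Q$, with $m^{1/2}\leq\deg Q\leq m^{3/4}$, which is a simple critical point of $F_1$, and is not critical for any other $F_i$.
\end{itemize}

\begin{prop}\label{PropLeaf}
Fix an admissible $\nu$, an effective divisor $B$, and positive integers $k_1,\dots,k_l$, with $k_1$ odd. If (a), (b) and (c) hold, then
\[\E_{s\in L(E-B)}\prod_{i=1}^l\nu(Z_{pE}(F_i+s^p))^{k_i}=o(1).\]
\end{prop}

\begin{proof}
Nothing changes if $E$ is replaced by $E+\dv(y)$, and $F_i$ by $F_i/y^p$. We use this to spread $E$ out. Fix a finite set $S$ of at least $8p$ closed points, containing the exceptional ones. The divisor
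\[E-\sum_{P\in S}\Big\lfloor\frac{m-g}{\#S\,\deg P}\Big\rfloor P\]
has bounded degree $\geq g$, so it is equivalent to an effective one. For large $m$, we may thus assume that $E$ satisfies the assumptions of Proposition \ref{PropFact}, that its support has bounded degree, and that $p\ord_P(E)\deg P\leq m/4$ for all $P$.

Up to sign, the function to be averaged is then a product of local factors $\varphi_{i,P}^{k_i}$. Set aside
\[\psi:=\varphi_{1,Q}^{k_1}=\varphi_{1,Q}.\]
To each remaining factor, we attach a multiple $M$ of $P$, such that the factor is $L(E-M)$-mild.

In cases i) and ii) of Proposition \ref{PropFact}, take $M=P$. In case i), the factor is invariant. In case ii), $x$ is constant on cosets of $L(E-P)$, and $y^3=y\cdot y^2$ is a polynomial map of degree $\leq2$ over $\F_2$, whose third differences vanish. By (a), $\deg M\leq(1-\eta)m$.

In the other cases, either $P\in\supp E$, or $p=2$ and $e_P\geq4$. Take $M=n_PP$. By (b) and the choice of $E$, we have $\deg M\leq m/2$.

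The total degree of these divisors is $O(m)$. We can therefore gather the factors in $b=O(1)$ groups, in such a way that the sum $M_j$ of the divisors of the $j$-th group has degree $\leq(1-\eta)m$. [Merge groups as long as possible. At the end, at most one of them has degree $\leq(1-\eta)m/2$.] Apply Lemma \ref{LemVdC}, with
\[W=L(E-B),\qquad H_j=L(E-B-M_j).\]

By (c), the point $Q$ lies on none of $E,B,M_j$, for large $m$. Since $\deg(E-B-M_j-2Q)>2g-2$, each $H_j$ surjects onto $\cO_Q/\mathfrak m_Q^2$. Moreover, raising to the $p$-th power is an additive bijection of $\F_Q$. Put $r=3b$. For odd $p$, the upper bound of Lemma \ref{LemVdC} is thus
\[\E\ \chi_Q\Big(\prod_I(x+x_I)\Big).\]
For $p=2$, it is
\[\E\ (-1)^{\Tr\sum_I(y+y_I)^3/(a_3^2(x+x_I))},\]
a term being zero when a denominator vanishes. In both formulas, the variables $x,x_1,\dots,x_r,y,y_1,\dots,y_r$ are independent and uniform in $\F_Q$.

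Outside an event of probability $O(|Q|^{-1})$, the $2^r$ sums $x_I$ are distinct and $y\neq0$. Averaging over $x$, and using (\ref{WeilOdd}) or (\ref{WeilEven}), we get the bound $O(|Q|^{-1/2})=o(1)$.
\end{proof}

Conditions (b) and (c) are almost always satisfied.

\begin{lem}\label{LemGeneric}
Fix $l$ and an effective divisor $B$. Let $G_1,\dots,G_l\in L(pE)$, with $dG_i\neq dG_1$ for $i\geq2$. Put $F_i=F+G_i$, for $F$ uniform in $L(pE-B)$. With probability $1-o(1)$, all $dF_i$ are nonzero, and (b) and (c) hold.
\end{lem}

\begin{proof}
By Remark \ref{RemLocal} and Lemma \ref{LemRR} ii), applied to $Y=eP$, the probability that $dF_i$ is nonzero, with multiplicity $e$ at $P$, is $O(|P|^{-\lfloor e/2\rfloor})$. The series
\[\sum_P\sum_{e\geq4}|P|^{-\lfloor e/2\rfloor}\]
converges. Its terms with $e\deg P>m/10$ thus add up to $o(1)$. This takes care of (b).

For (c), consider the points $Q$ with degree in $[m^{1/2},m^{3/4}]$, discarding the $O(m)$ points which lie on some $R(dG_i-dG_1)$, $i\geq2$. Such a $Q$ cannot be critical for both $F_1$ and $F_i$. By Remark \ref{RemLocal} and Lemma \ref{LemRR} i), the events ``$Q$ is a simple critical point of $F_1$'' are pairwise independent, with probabilities $|Q|^{-1}-|Q|^{-2}$. The sum of these probabilities tends to infinity. By Chebyshev's inequality, one of the events occurs with probability $1-o(1)$. When it does, no $dF_i$ is zero.
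\end{proof}

\section{Proof of Theorem B.}\label{SecB}

Let $\kappa$ be the constant of Proposition \ref{PropFri}. It suffices to prove the inequality along a subsequence of any given sequence of data $(D,h_1,\dots,h_l,\Phi)$, with $\deg D\to\infty$.

The statement is invariant under linear equivalence, and $\mathrm{Pic}(C)/p$ is finite. We may therefore assume that
\[D=D_0+pE_0,\]
with $D_0$ fixed. Normalizing $\Phi(0)=0$, we may also assume that $\Phi$ converges uniformly on $[-\kappa,\kappa]^l$, and then that it is a fixed function on that cube.

\subsection{Many directions.}
Fix a large integer $J>l^2+p$. Since $K$ has dimension $p$ over the infinite field $K^p$, we can fix $t_1,\dots,t_J\in K$, any $p$ of which form a basis. Put
\[E_j=E_0+\Big\lceil\frac{D_0+\dv(t_j)}p\Big\rceil,\qquad A_j=pE_j-D-\dv(t_j).\]
The divisor $A_j$ is effective, and does not depend on $E_0$. For $0\neq y\in L(D)$, we have $y/t_j\in L(pE_j)$ and
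\begin{equation}\label{Shift}
Z_{pE_j}(y/t_j)=Z_D(y)+A_j.
\end{equation}
The leaves in the $j$-th direction are the cosets of
\[U_j:=\{t_js^p:\ s\in L(E_j-A_j-B)\}\subset L(D-B).\]

\begin{lem}\label{LemSpan}
There is a fixed divisor $B'\geq B$, such that $U:=L(D-B')$ is contained in the sum of any $p$ of the $U_j$.
\end{lem}

\begin{proof}
Let $I$ be a set of $p$ indices. The map
\[\bigoplus_{j\in I}\cO(E_j-A_j-B)\longrightarrow\Fr_*\cO(D-B),\qquad(s_j)\longmapsto\sum t_js_j^p,\]
is an injection between vector bundles of rank $p$. It is the twist by $\cO(E_0)$ of a fixed map. Its image thus contains $\Fr_*\cO(D-B)\otimes\cO(-Y)=\Fr_*\cO(D-B-pY)$, for a fixed effective $Y$, which we can choose independent of $I$. Take global sections.
\end{proof}

Let $S_j\subset L(D)$ be the set of $y$ such that $d(y/t_j)\in\Ex(E_j)$ is friable. It is invariant under $U_j$. For large $\deg D$, the image of $U$ under $y\mapsto d(y/t_j)$ contains $\Ex(E_j-A_j-B')$. By Proposition \ref{PropFri}, the set $S_j$ has density at least $1/\kappa$ in every coset of $U$. We can thus define
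\[w_j(y):=\frac{1_{S_j}(y)}{\E_{u\in U}\,1_{S_j}(y+u)}\in[0,\kappa].\]
This weight is invariant under $U_j$, is supported on $S_j$, and has mean $1$ on every coset of $U$.

Each difference $h_i-h_{i'}$, for $i\neq i'$, lies on at most one of the lines $t_jK^p$. Discard the indices $j$ for which this happens. There remains a set $\mathcal J$ of at least $J-l^2$ indices, which we may assume to be constant along our sequence. Let $w$ be the average of the $w_j$, for $j\in\mathcal J$.

\begin{lem}\label{LemVar}
For every $h\in L(D)$, one has
\[\E_{z\in L(D-B)}\,|w(z+h)-1|^2\leq\frac{p\kappa}{\#\mathcal J}.\]
\end{lem}

\begin{proof}
Expand $z\mapsto w_j(z+h)-1$ in characters of $L(D-B)$. Only characters which are trivial on $U_j$, and nontrivial on $U$, occur. By Lemma \ref{LemSpan}, a given character occurs for fewer than $p$ values of $j$. The Cauchy--Schwarz inequality and Parseval's identity give
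\[\E\Big|\sum_{j\in\mathcal J}(w_j-1)\Big|^2\leq p\sum_{j\in\mathcal J}\E\,|w_j-1|^2\leq p\kappa\,\#\mathcal J.\qedhere\]
\end{proof}

\subsection{Each direction gives symmetric signs.}
For $j\in\mathcal J$ and $z$ uniform in $L(D-B)$, consider the random vector
\[X^{(j)}:=\big(w_j(z+h_i)\,\nu(Z_D(z+h_i))\big)_{1\leq i\leq l}\in[-\kappa,\kappa]^l.\]
We claim that $\E\prod_i(X_i^{(j)})^{k_i}=o(1)$, for all fixed exponents $k_i\geq0$ which are not all even.

Dropping the indices with $k_i=0$ and renumbering, assume that all $k_i$ are positive and that $k_1$ is odd. Average first over the leaf $z+U_j$, on which the weights are constant. Put $F_i=(z+h_i)/t_j$. By (\ref{Shift}), what remains is the average of Proposition \ref{PropLeaf}, for the divisors $E_j$ and $A_j+B$, and for the admissible function $Z\mapsto\nu(Z-A_j)$ (extended by zero).

The product of the weights is bounded, and it vanishes unless (a) holds. Since $j\in\mathcal J$, the differentials $d(h_i/t_j)$ are distinct. By Lemma \ref{LemGeneric}, conditions (b) and (c) then hold for a proportion $1-o(1)$ of all $z$. The claim follows.

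Passing to a subsequence, the law of $X^{(j)}$ converges to that of some vector $X$. A measure on a cube is determined by its moments. By the claim, $X$ thus has the same law as $(r_iX_i)_i$, where $\mathbf r=(r_i)$ is independent of $X$. The function $x\mapsto\E\,\Phi((r_ix_i)_i)$ is convex, so it reaches its maximum on the cube at a vertex. Hence
\[\E\,\Phi(X^{(j)})\leq\E\,\Phi(\kappa\mathbf r)+o(1).\]

By convexity, the same bound holds for the average of the $X^{(j)}$, which is the vector with coordinates $w(z+h_i)\nu(Z_D(z+h_i))$. By Lemma \ref{LemVar}, replacing $w$ by $1$ changes the expectation of $\Phi$ by at most $l\sqrt{p\kappa/(J-l^2)}$. As $J$ can be taken arbitrarily large, Theorem B is proved.\qed

\section{Proof of Theorem A.}\label{SecA}

Denote by $\Sigma$ the average to be bounded.

We may assume that $\nu$ is admissible, as well as multiplicative. Indeed, replace $\nu(jP)$ by $\mu(jP)$ whenever $j\deg P>T$. By Lemma \ref{LemRR} ii), this changes $\Sigma$ by $O(\sum|P|^{-j})$, the sum being over the pairs $(P,j)$ whose value is actually modified. This is the tail of a convergent series, which is small for large $T$.

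\subsection{Dilations.}
Put $B=\sum B_i$. Fix integers $d_0<d_1$, with $d_0$ large. In particular, no point of degree $\geq d_0$ is exceptional, or lies on $B$. Until the last line of the proof, implied constants are independent of $d_0$ and $d_1$.

By the pigeonhole principle, for each $d\in[d_0,d_1]$ there is a set $\cP_d$ of closed points of degree $d$, all in the same ray class modulo $B$, such that
\[\frac1d\ll\frac{\#\cP_d}{q^d}\leq\frac1d.\]
Put $\Lambda=\sum_dq^{-d}\#\cP_d$. Then $\Lambda\leq\log d_1$, and $\Lambda\to\infty$ with $d_1$, for given $d_0$.

Let $\Pi$ be the sum of all points of all the $\cP_d$. Let $\cC$ be the set of divisors $c=\sum_dP_d$, with $P_d\in\cP_d$. Fix $c_0\in\cC$, and choose for each $c\in\cC$ a function $\gamma_c$, with
\[\dv(\gamma_c)=c-c_0,\qquad\gamma_c\equiv1\bmod B.\]
Put $D_i=D+B_i+c_0$. For $f\in L(D)$, we have
\begin{equation}\label{Dilate}
Z_{D_i}(\gamma_c(f+h_i))=c+Z_i(f).
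\end{equation}

Put $V=L(D+c_0-3\Pi)$. The congruence on $\gamma_c$ ensures that all $(\gamma_c-\gamma_{c'})h_i$ lie in $L(D+c_0)$. Choose a subspace $W\subset L(D+c_0)$ containing them, such that $W+V=L(D+c_0)$ and $\dim W\leq k\,\#\cC+3\deg\Pi$. Define a set of \emph{edges}
\[\cE:=\{(c,y)\in\cC\times W:\ y\in L(D+c_0-c)\}.\]
Its cardinality is bounded independently of $D$ and of the $h_i$. For large $\deg D$, each $c$ occurs in $\#W/|c|$ edges, and $\#\cE\geq q^{d_1}$. The $i$-th \emph{vertex} of $e=(c,y)$ is
\[v_i(e):=y+\gamma_ch_i\in L(D_i).\]

Let $e=(c,y)\in\cE$ and $z\in V$ be independent and uniform, and put $f=(y+z)/\gamma_c$. Then $(c,f)$ is uniform in $\cC\times L(D)$, and
\[z+v_i(e)=\gamma_c(f+h_i).\]
Since $z$ vanishes on $3\Pi$, formula (\ref{Dilate}) shows that $\min(2,\ord_PZ_i(f))$ depends only on $e$, for every point $P$ of $\Pi$.

\subsection{Most vertices lie on many edges.}
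Let $m_i(e)$ be the number of edges $e'$ with $v_i(e')=v_i(e)$. Such an edge $e'=(c',y')$ is determined by $c'$, through $y'=y+(\gamma_c-\gamma_{c'})h_i\in W$. Conversely, this formula defines an edge if and only if the section $v_i(e)\in L(D_i)$ vanishes on $c'$. By (\ref{Dilate}), if $Z_i(f)$ is disjoint from $c$, then
\[m_i(e)=\prod_d(1+\omega_d),\qquad\omega_d:=\#\{P\in\cP_d:\ P\leq Z_i(f)\}.\]

By Lemma \ref{LemRR} i), the $\omega_d$ are independent binomial variables, with parameters $\#\cP_d$ and $q^{-d}$. Let $A$ be the mean of $\sum_d\log(1+\omega_d)$. It does not depend on $i$. The event $\omega_d\geq1$ has probability at least $\E\,\omega_d/2$, whence
\[\Lambda/3\leq A\leq\Lambda.\]
As $\log^2(1+x)\leq x$, the variance of that sum is at most $\Lambda$. Put
\[m_\pm:=\exp\Big(\Big(1\pm\frac1{4k}\Big)A\Big).\]

Say that an edge $e$ is \emph{good} if, for every $i$, the divisor $Z_i(f)$ is disjoint from $c$ and has multiplicity $\leq1$ along $\Pi$, and if $m_-\leq m_i(e)\leq m_+$. These conditions depend only on $e$. By Lemma \ref{LemRR} i) and Chebyshev's inequality, the proportion of bad edges is $O(q^{-d_0}+A^{-1})$.

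Let $\mathcal V_i$ be the set of $i$-th vertices of good edges. Each of them has at least $m_-$ preimages in $\cE$, so
\begin{equation}\label{Few}
\#\mathcal V_i\leq\#\cE/m_-.
\end{equation}

For $v\in\mathcal V_1$, put $X_v(z)=\nu(Z_{D_1}(z+v))$. For $i\geq2$ and $v\in\mathcal V_i$, let $\xi_{i,v}(z)$ be the value of $\beta_i$ on the part of $Z_{D_i}(z+v)$ away from $\Pi$. If $e$ is good, (\ref{Dilate}) and multiplicativity give
\[\nu(Z_1(f))\prod_{i\geq2}\beta_i(Z_i(f))=\theta(e)\,X_{v_1(e)}(z)\prod_{i\geq2}\xi_{i,v_i(e)}(z).\]
Here $\theta(e)$ is the product of $\nu(c)=\pm1$ and of the values of the $\beta_i$ on the parts of the $Z_i(f)$ along $\Pi$. It depends only on $e$, and $|\theta(e)|\leq1$.

Let $\cE_v$ be the set of good edges with first vertex $v$, and put
\[Y_v(\xi):=\sum_{e\in\cE_v}\theta(e)\prod_{i\geq2}\xi_{i,v_i(e)}.\]
We have obtained
\begin{equation}\label{Main}
\Sigma=\E_{z\in V}\frac1{\#\cE}\sum_{v\in\mathcal V_1}X_v(z)Y_v(\xi(z))+O(q^{-d_0}+A^{-1}).
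\end{equation}

\subsection{Sampling.}
Put $\rho=\exp(-3A/(4k))$ and $\sigma=\rho^{k-1}$. Then
\begin{equation}\label{Param}
\sigma m_-\geq\exp(A/4),\qquad\rho m_+/m_-=\exp(-A/(4k)).
\end{equation}
Form a random set $R$ of pairs $(i,v)$, with $i\geq2$ and $v\in\mathcal V_i$, by selecting each pair independently with probability $\rho$. Say that a good edge $e$ is \emph{kept} if $(i,v_i(e))\in R$ for all $i\geq2$. This has probability $\sigma$.

For $e=(c,y)\in\cE_v$, we have
\[v_i(e)=v+\gamma_c(h_i-h_1).\]
Since $h_i\neq h_1$, the map $v_i$ is injective on $\cE_v$. The edges of $\cE_v$ are thus kept independently of each other.

Define $Y_v^R(\xi)$ as $\sigma^{-1}$ times the sum defining $Y_v(\xi)$, restricted to kept edges. It only involves the coordinates of $\xi$ indexed by $R$. For given $\xi$, with coordinates of modulus $\leq1$, it has mean $Y_v(\xi)$, and variance at most $\#\cE_v/\sigma$. Therefore, replacing $Y_v$ by $Y_v^R$ in (\ref{Main}) creates an error whose mean absolute value is at most
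\begin{equation}\label{Err}
\frac1{\#\cE}\sum_v\sqrt{\#\cE_v/\sigma}\leq\sqrt{\frac{\#\mathcal V_1}{\sigma\,\#\cE}}\leq\exp(-A/8),
\end{equation}
by Cauchy--Schwarz, (\ref{Few}) and (\ref{Param}).

For $x\in\R^{\mathcal V_1}$, put
\[\Phi_R(x):=\sup_\xi\frac1{\#\cE}\Big|\sum_vx_vY_v^R(\xi)\Big|,\]
where $\xi$ runs through the closed unit polydisc of $\mathbb C^R$. This function is convex, and $\sigma^{-1}$-Lipschitz for the sup norm. Apply Theorem B to $\sigma\Phi_R$, with the divisor $D_1$, the fixed divisor $B_1+3\Pi$, and the set of shifts $\mathcal V_1$, which has bounded cardinality. We get, uniformly in $R$,
\begin{equation}\label{Dom}
\E_{z\in V}\,\Phi_R(X(z))\leq\kappa\,\E\,\Phi_R(\mathbf r)+o(1).
\end{equation}

It remains to bound the right side. The polynomial $\sum_vx_vY_v^R(\xi)$ is homogeneous of degree $k-1$ in $\xi$, and affine in each coordinate. The unit disc lies in the convex hull of $\sqrt2\,\mu_4$, where $\mu_4$ is the group of fourth roots of unity. Up to a factor $2^{k/2}$, the supremum may thus be taken over the $4^{\#R}$ points of $\mu_4^R$.

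At these points, $|Y_v^R(\xi)|\leq N_v$, where $\sigma N_v$ is the number of kept edges in $\cE_v$. Hoeffding's inequality and a union bound give
\[\E\,\Phi_R(\mathbf r)\ll\frac1{\#\cE}\Big((1+\#R)\sum_vN_v^2\Big)^{1/2}.\]
Now average over $R$. By (\ref{Few}), $\E\,\#R\leq\rho k\,\#\cE/m_-$. Since $\#\cE_v\leq m_+$ and $\sigma^{-1}\leq m_+$, we also have
\[\E\sum_vN_v^2\leq\sum_v\big((\#\cE_v)^2+\#\cE_v/\sigma\big)\leq2m_+\#\cE.\]
By Cauchy--Schwarz, (\ref{Param}), and $m_+\leq d_1^2$, it follows that
\[\E_R\,\E\,\Phi_R(\mathbf r)\ll\Big(\frac{m_+}{\#\cE}+\frac{\rho m_+}{m_-}\Big)^{1/2}\leq d_1q^{-d_1/2}+\exp(-A/(8k)).\]

Together with (\ref{Main}), (\ref{Err}) and (\ref{Dom}), this gives
\[|\Sigma|\ll q^{-d_0}+A^{-1}+\exp(-A/(8k))+d_1q^{-d_1/2}+o(1).\]
Choose $d_0$ large, then $d_1$, and finally $\deg D$. Theorem A is proved.\qed

\section*{Appendix: variations on Theorem A}

We first spell out what Theorem A says about the Liouville function. Over the integers, Corr\'adi and K\'atai \cite{CK} conjectured that $\sum_{0<n<N}\lambda(n)\lambda(N-n)=o(N)$. The shift is then as large as the variable, which our uniformity allows.

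\begin{cor}
Fix $C$ and $k$, and let $\deg D\to\infty$.
\begin{itemize}
\item[i)] Uniformly in distinct $h_1,\dots,h_k\in L(D)$, the vector $(\lambda(Z_D(f+h_i)))_i$ takes each value of $\{\pm1\}^k$ for a proportion $2^{-k}+o(1)$ of all $f\in L(D)$.
\item[ii)] Uniformly in $0\neq h\in L(D)$,
\[\sum_{\substack{f_1,f_2\in L(D)\\ f_1+f_2=h}}\lambda(Z_D(f_1))\lambda(Z_D(f_2))=o(q^{\deg D}).\]
\end{itemize}
\end{cor}

\begin{proof}
For i), expand $\prod_i\frac12(1\pm\lambda(Z_D(f+h_i)))$, and apply Theorem A to each nonconstant term. For ii), use $Z_D(h-f)=Z_D(f-h)$.
\end{proof}

In genus zero, Theorem A takes the following form.

\begin{cor}
Fix nonzero $a_1,\dots,a_k\in\F_q[T]$. Let $b_i\in\F_q[T]$ satisfy $\deg b_i<n+\deg a_i$, and $a_1b_i\neq a_ib_1$ for $i\geq2$. Let $\beta_2,\dots,\beta_k$ be multiplicative functions on nonzero ideals, bounded by $1$. Then, uniformly in the $b_i$ and the $\beta_i$,
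\[\sum_{f\text{ monic of degree }n}\mu(a_1f+b_1)\prod_{i\geq2}\beta_i(a_if+b_i)=o(q^n).\]
\end{cor}

\begin{proof}
Take $C=\mathbb P^1$, $D=(n-1)\infty$ and $h_i=T^n+b_i/a_i$. Let $B_i$ be the sum of $\infty$ and of the divisor of zeros of $a_i$.
\end{proof}

Finally, curves of higher genus give information about $\F_q[T]$ itself, on polynomials of arbitrary degree in several variables.

\begin{cor}
Fix $k$, a finite extension $K/\F_q(T)$ of degree $d$, and a basis $\alpha_1,\dots,\alpha_d$ of the integral closure of $\F_q[T]$ in $K$. Consider the norm form
\[\mathcal N(x_1,\dots,x_d)=N_{K/\F_q(T)}(x_1\alpha_1+\cdots+x_d\alpha_d).\]
Let $\mathcal X_n\subset\F_q[T]^d$ be the set of vectors with coordinates of degree $<n$. Then, uniformly in distinct $h_1,\dots,h_k\in\mathcal X_n$,
\[\sum_{x\in\mathcal X_n}\lambda\big(\mathcal N(x+h_1)\cdots\mathcal N(x+h_k)\big)=o(q^{dn}).\]
\end{cor}

\begin{proof}
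Let $C$ be the curve of $K$, over its full field of constants. Let $\nu(Z)$ be the Liouville function of the norm of the part of $Z$ away from the poles of $T$. At a finite point $P$, we have $\nu(P)=-1$ if $P$ has residue degree one over $\F_q[T]$. The sum of the $|P|^{-1}$ over the other points converges, so $\nu$ is of M\"obius type.

View $\mathcal X_n$ inside $K$. All norms on $K\otimes_{\F_q(T)}\F_q((1/T))$ are equivalent. Hence there is a fixed effective divisor $B$, supported on the polar divisor $(T)_\infty$, such that
\[L(n(T)_\infty-B)\subset\mathcal X_n\subset L(n(T)_\infty+B)\]
for all $n$. Apply Theorem A to each coset of the left-hand space in $\mathcal X_n$, with $B_i=2B$ and $\beta_i=\nu$.
\end{proof}

\end{document}
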